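# Repulsion, towers, traps

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper disproves the conjecture of Tóth and Werner that the one-dimensional Brownian polymer of Durrett and Rogers moves on the scale $t^{2/3}$ whenever its interaction is odd, repulsive and of short range. Consider a radial repulsive interaction of finite range which vanishes to order $p>1$ at the origin. Under mild regularity conditions, the polymer almost surely travels a distance only $t^{o(1)}$ by time $t$. This holds in every dimension and at every strength of interaction, and the class includes infinitely smooth examples. The proof shows that, with probability $T^{-o(1)}$, the polymer builds a pyramid of potential wells which detains it for time $T$. It follows also that the zero-speed conjecture of Durrett and Rogers is true for these interactions, and for a Baire-generic interaction. Both conjectures remain open for positive definite potentials.

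## 1. Introduction

The *Brownian polymer* of Durrett and Rogers [3] is the solution in $\mathbb R^d$ of
$$
\mathrm dX_t=\mathrm dB_t+b_t(X_t)\,\mathrm dt,\qquad b_t(x)=\int_0^t f(x-X_s)\,\mathrm ds,\qquad X_0=0. \tag{1}
$$
Here $B$ is Brownian motion and the interaction $f$ is bounded and Lipschitz. We call $b_t$ the *force* exerted by the occupation measure. When $f$ points away from the origin, the process is pushed away from its own past. It is then a continuous counterpart of the "true" self-avoiding walk of Amit, Parisi and Peliti [1]. Tóth [11] established the scaling $t^{2/3}$ for a version of that walk on $\mathbb Z$, and Tóth and Werner [12] constructed the corresponding limit process.

Two conjectures have guided work on the one-dimensional polymer. Suppose that $f$ is odd and compactly supported, with $xf(x)\ge0$. Durrett and Rogers conjectured that $X_t/t\to0$ almost surely. Tóth and Werner conjectured that, under the same hypotheses (and with $f\not\equiv0$), the polymer is superdiffusive, with $X_t/t^{2/3}$ converging to a non-degenerate law. Both conjectures are recorded by Mountford and Tarrès [9, Section 1.5]. They appear again in Tarrès, Tóth and Valkó [10, Section 1.1], where $f$ is taken to be odd and rapidly decreasing, with $\operatorname{sgn}f(x)=\operatorname{sgn}x$.

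Progress has largely concerned the case $f=-\nabla V$ with $V$ positive definite, when a stationary Gaussian field is added to the drift. In that setting [10] proves zero speed, and bounds the variance between $t^{5/4}$ and $t^{3/2}$ (the lower bound in the sense of Laplace transforms). Giles and Gräfner [6] extend these bounds to singular potentials. Horváth, Tóth and Vető [8] obtain a central limit theorem for $d\ge3$.

There have also been indications that repulsion can produce trapping. Erschler, Tóth and Werner [4, Section 2.3] describe a scenario in which a lattice walk, repelled only by second-neighbour edges, accumulates local time at two places and is then caught between them. They propose a "slow phase" on this basis. Grassberger [7] observed self-trapping numerically for another lattice model. Our construction begins from the two-pile trap of [4], and applies to the following class of interactions.

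**Definition 1.** An interaction is *repulsive of range $R$* if it is Lipschitz and $f(x)=\varphi(|x|)\,x/|x|$, where $\varphi\ge0$ vanishes on $[R,\infty)$. It is *flat* if in addition:

1. $\varphi(\rho)=\rho^p\psi(\rho)$ for some $p>1$, where $\psi\in C^1[0,\infty)$ is positive on $[0,R)$;
2. $\varphi$ is non-increasing on $[r_0,R]$ for some $r_0<R$.

For $d=1$ the repulsive interactions are exactly the Lipschitz ones satisfying the hypotheses of Durrett and Rogers. An infinitely smooth flat example is any positive multiple of
$$
f(x)=|x|^2\,x\,\exp\big(-1/(1-|x|^2)\big)\,\mathbf 1_{\{|x|<1\}}.
$$

Our main aim is to show that, for every flat interaction and in every dimension,
$$
t^{-\varepsilon}\sup_{s\le t}|X_s|\longrightarrow0\qquad\text{almost surely and in mean, for every }\varepsilon>0
$$
(Theorem 12). This refutes the Tóth–Werner conjecture as stated in [9], and Corollary 13 refutes the form stated in [10]. The potential of a flat interaction has vanishing Hessian at the origin. It is therefore not positive definite, so there is no conflict with the results cited above. A further aim is to prove the Durrett–Rogers conjecture for a generic interaction (Theorem 14).

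A single trap does not suffice. Two concentrations of occupation measure of mass $H$, which we call *towers*, can be created by brute force with probability $\exp(-O(H^3))$. The well between them holds the polymer only for a time of about $H^{(p+1)/2}$. However, while it waits the polymer builds a new tower of that larger mass, at almost no cost in probability. Neighbouring new towers form deeper wells, and so on. After $n$ generations the holding time is doubly exponential in $n$, although only polynomially many towers have been needed.

Section 2 studies one well, and shows that the time and direction of escape can be prescribed cheaply. Section 3 assembles the wells into a pyramid. Section 4 shows that the polymer has frequent opportunities to build a pyramid, whatever its past, and deduces the main results. Section 5 lists some remaining questions.

Throughout, $c$ and $C$ denote positive constants which may change from line to line. We use two standard consequences of Girsanov's theorem and the Cauchy–Schwarz inequality. If $\mathbb P,\mathbb P'$ are the laws of Brownian motions with bounded adapted drifts, and the drift functionals differ by at most $K$ up to time $T$ and agree afterwards, then
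$$
\mathbb P'[E]\ge e^{-K^2T}\,\mathbb P[E]^2,\qquad |\mathbb P'[E]-\mathbb P[E]|\le\big(e^{K^2T}-1\big)^{1/2}. \tag{2}
$$

## 2. Escape from a single well

In this section and the next, $f$ is flat. We first follow the polymer as it fills a well of large stiffness $\kappa$.

### 2.1. Choice of scales

Fix $\varepsilon\in(0,1)$ and $J\ge4$. Put
$$
A=\frac{p+1}2,\qquad q=\min(p,2),\qquad W(z)=\frac{|z|^2}{2}-\frac{|z|^{p+1}}{p+1},\qquad w=\frac{p-1}{p+1},
$$
so that $2W=w$ on the unit sphere. For large $\kappa$ define
$$
L^2=\frac{(1+\varepsilon)(A+1)}{w}\log\kappa,\qquad u=\frac{L}{\sqrt\kappa},\qquad M=\frac{\kappa u^{1-p}}{\psi(0)},\qquad \gamma=L^{-1/2}. \tag{3}
$$
At distance $u$, a point mass $M$ approximately balances the restoring force of the well. Writing $N=\kappa M$, we have
$$
M=\kappa^{A}L^{1-p}/\psi(0),\qquad e^{-wL^2}=N^{-1-\varepsilon+o(1)}. \tag{4}
$$

Let $g$ be a bounded Lipschitz vector field with
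$$
|g(x)+\kappa x|\le\eta\kappa|x|+\|f\|_\infty\qquad\text{for }|x|\le(J+1)u. \tag{5}
$$
Let $Y$ solve (1) with the additional drift $g(Y_t)$, started from $|Y_0|\le\gamma u$. Limits in this section are taken as $\kappa\to\infty$ and $\eta\to0$, uniformly in $g$ and $Y_0$.

The rescaled process $Z_t=Y_{t/\kappa}/u$ satisfies $\mathrm dZ=L^{-1}\mathrm d\widetilde B+D\,\mathrm dt$ for a Brownian motion $\widetilde B$, where
$$
D_t=\frac{g(uZ_t)}{\kappa u}+\frac1N\int_0^t\widetilde f(Z_t-Z_s)\,\mathrm ds,\qquad \widetilde f(z)=\frac{\psi(u|z|)}{\psi(0)}|z|^{p-1}z.
$$
Put $N'=N(1+M^{-\varepsilon})$ and $m_t=N^{-1}\int_0^t|Z_s|^2\,\mathrm ds$. So long as $t\le N'$, $m_t\le2\gamma^2$ and $\sup_{s\le t}|Z_s|\le J+1$, we have
$$
D_t=-Z_t+\frac tN|Z_t|^{p-1}Z_t+o(1), \tag{6}
$$
$$
|D_t+Z_t|\le\eta|Z_t|+C|Z_t|^p+C\gamma^q. \tag{7}
$$
For (6), note that $\widetilde f$ is uniformly Lipschitz on bounded sets and that $N^{-1}\int_0^t|Z_s|\,\mathrm ds\le2\gamma$. For (7), use the bound $|\widetilde f(z-z')|\le C(|z|^p+|z'|^q)$ on bounded sets, together with Hölder's inequality.

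### 2.2. Holding and escaping

Choose $\lambda\in(0,2)$ and $0<z_1<\beta<1$ such that
$$
\lambda\Big(\frac{\beta^2}{2}-\frac{\beta^{p+1}}{p+1}\Big)-z_1^2>\frac{w}{1+\varepsilon/2}. \tag{8}
$$
Let $\tau$ be the first time at which $|Z_t|=\beta$, or $m_t=\gamma^2$, or $t=N'$.

**Lemma 2.** $\mathbb P[\tau=N']\to1$.

*Proof.* Before $\tau$ we have $Z\cdot D\le-c|Z|^2+C\gamma^{2q}$. This follows from (7) when $|Z|$ is below a small fixed constant, and from (6) otherwise. Itô's formula for $|Z|^2$ now gives
$$
\mathbb E[m_\tau]\le C\big(N^{-1}+\gamma^{2q}+L^{-2}\big)=o(\gamma^2),
$$
because $q>1$. Hence $\mathbb P[m_\tau=\gamma^2]\to0$.

Next, $\nabla W(z)=(1-|z|^{p-1})z$, so (6) gives $\nabla W(Z)\cdot D\le-|\nabla W(Z)|^2+o(1)$ before $\tau$. The drift of $\Psi=\exp(\lambda L^2W(Z))$ is therefore at most
$$
\Psi L^2\big(-\lambda(1-\lambda/2)|\nabla W(Z)|^2+o(1)\big).
$$
This is eventually negative for $z_1\le|Z|\le\beta$, and is at most $L^2e^{z_1^2L^2}$ for $|Z|\le z_1$. Also $\Psi_0\le e^{z_1^2L^2}$. Optional stopping, (8) and (4) yield
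$$
\mathbb P[|Z_\tau|=\beta]\le CNL^2\exp\Big(-\frac{wL^2}{1+\varepsilon/2}\Big)\to0.\qquad\square
$$

Thus escape by time $N'$ is unlikely. The scales (3) make it only mildly unlikely, even if the direction of escape is prescribed.

**Lemma 3.** *Let $\kappa$ be sufficiently large and $\eta$ sufficiently small. For every unit vector $\omega$ there is a stopping time $\zeta$ with $\mathbb P[\zeta<\infty]\ge M^{-6\varepsilon}$ such that, on $\{\zeta<\infty\}$:*

1. $M\le\zeta\le M+M^{1-\varepsilon}$;
2. $|Y_t|\le u$ *for* $t\le\zeta-1$, *and* $|Y_t|\le(J+1)u$ *for* $t\le\zeta$;
3. $|Y_\zeta-Ju\omega|\le u$.

*Proof.* We use the classical exit path of Freidlin and Wentzell [5, Chapter 4]. Put $\alpha=\varepsilon w/(1+\varepsilon)$. There is a constant $S$ such that each $z$ with $|z|\le\beta$ is joined to $J\omega$ by a path $\chi:[0,S]\to\mathbb R^d$ of uniformly bounded speed, with $|\chi|\le J$ and
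$$
\frac12\int_0^S|\dot\chi+\nabla W(\chi)|^2\,\mathrm dt\le w+\alpha .
$$
To construct it, take $\delta$ small. Follow $\dot\chi=-\nabla W$ until $|\chi|\le\delta$. Move at unit speed to $0$, wait there as necessary, and move to $\delta\omega$. Follow $\dot\chi=+\nabla W$ to $(1-\delta)\omega$, move at unit speed to $(1+\delta)\omega$, and follow $\dot\chi=-\nabla W$ to $J\omega$. The uphill portion contributes at most $w$ to the action. The unit-speed portions contribute $O(\delta)$, and the rest contributes nothing.

Put $t_j=N+jS$ for those $j\ge0$ with $t_j+S\le N'$. Let $E_j$ be the event that $\tau>t_j$ and that $|Z_{t_j+t}-\chi_t|\le\gamma$ for $t\le S$, where $\chi$ starts from $Z_{t_j}$. These events are disjoint, since $\tau<t_j+S$ on $E_j$.

Condition on the past at $t_j$, with $\tau>t_j$, and restart the clock. Let $\mathbb Q$ be the measure under which $Z$ has drift $\dot\chi$. Then $B'=L(Z-\chi)$ is a $\mathbb Q$-Brownian motion, and
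$$
\frac{\mathrm d\mathbb P}{\mathrm d\mathbb Q}=\exp\Big(-L\int_0^S(\dot\chi-D)\cdot\mathrm dB'-\frac{L^2}2\int_0^S|\dot\chi-D|^2\,\mathrm dt\Big).
$$
Until $|B'|$ reaches $\gamma L=\sqrt L$, estimate (6) applies and gives $D=-\nabla W(\chi)+o(1)$. With $\mathbb Q$-probability tending to one, $|B'|$ stays below $\sqrt L$ and the first term in the exponent has modulus at most $L^{3/2}$. So the conditional probability of $E_j$ is at least
$$
e^{-(w+\alpha+o(1))L^2}=N^{-1-2\varepsilon+o(1)}.
$$

There are $\lfloor NM^{-\varepsilon}/S\rfloor$ values of $j$, and $N\le M^2$. By Lemma 2, the union of the $E_j$ has probability at least $M^{-5\varepsilon+o(1)}$. Set $\zeta=(t_j+S)/\kappa$ on $E_j$, and $\zeta=\infty$ elsewhere. $\square$

## 3. Pyramids of towers

We now apply Lemma 3 repeatedly. Towers will stand near sites of a lattice $r\mathbb Z^d$, with $r$ slightly less than $R$. Successive generations occupy the even and odd sublattices alternately.

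### 3.1. The lattice and the itinerary

Unit masses at the $2d$ *neighbours* $v=\pm re_i$ of the origin exert the force
$$
F(x)=\sum_vf(x-v).
$$
Call a unit vector $\omega$ *admissible* if it is $\pm e_i$ or $(\pm e_i\pm e_j)/\sqrt2$ with $i\ne j$. Put $a_\omega=r$ in the first case and $a_\omega=r/\sqrt2$ in the second.

**Lemma 4.** *For every $\theta>1$ there is $r\in(0.9R,R)$ with the following properties.*

1. *$F(0)=0$ and $DF(0)=-\sigma\,\mathrm{Id}$ with $\sigma>0$. The matrices $Df(v)$ are diagonal, and $\sum_v|\partial_if_i(v)|<\theta\sigma$ for each $i$.*
2. *If $\omega$ is admissible and $0<t<a_\omega$, then $F(t\omega)$ is a strictly negative multiple of $\omega$.*

*Proof.* Take $\Lambda$ large and put $r_1=\max(r_0,0.9R)$. The function $\varphi(\rho)e^{\Lambda\rho}$ is positive on $[r_1,R)$ and tends to zero at $R$. So there are $r$ arbitrarily close to $R$ such that
$$
\varphi(\rho)\ge\varphi(r)e^{\Lambda(r-\rho)}\quad\text{for }\rho\in[r_1,r],
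$$
and in particular $\varphi'(r)\le-\Lambda\varphi(r)$. The matrix $Df(\pm re_i)$ is diagonal, with one entry $\varphi'(r)$ and the others $\varphi(r)/r$. Thus
$$
\sigma=2|\varphi'(r)|-2(d-1)\frac{\varphi(r)}r,\qquad \sum_v|\partial_if_i(v)|=2|\varphi'(r)|+2(d-1)\frac{\varphi(r)}r .
$$
The first assertion follows for large $\Lambda$.

By symmetry $F(t\omega)$ is parallel to $\omega$. Let $j\in\{1,2\}$ be the number of non-zero coordinates of $\omega$. Put $a=a_\omega$, $h(\rho)=\varphi(\rho)/\rho$, $\rho_\pm^2=r^2\pm2at+t^2$ and $\rho_*^2=r^2+t^2$. Then
$$
\omega\cdot F(t\omega)=j\,h(\rho_-)(t-a)+j\,h(\rho_+)(t+a)+2(d-j)\,h(\rho_*)\,t .
$$
If $\rho_*\ge R$, only the first term survives, and it is negative because $0<\rho_-<r$.

Otherwise $t^2<R^2-r^2$. For $r$ close to $R$ this forces $t\le a/2$ and $r_1\le\rho_-\le r-t/2$. Hence $h(\rho_-)\ge h(r)(1+\Lambda t/2)$, while $h(\rho_+)$ and $h(\rho_*)$ are at most $h(r)$. Therefore
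$$
\omega\cdot F(t\omega)\le h(r)\,t\,(2d-\Lambda r/4)<0.\qquad\square
$$

Let $\ell$ be the least distance between distinct sites of equal parity. Thus $\ell=2r$ if $d=1$, and $\ell=\sqrt2\,r$ otherwise. Note that $\ell>R$. We need two geometric facts.

* **(G1)** Sites of opposite parity which are not neighbours are more than $\ell$ apart.
* **(G2)** A point at distance at least $\ell$ from both ends of a segment of length at most $\ell$ lies at distance at least $\sqrt3\,\ell/2>R$ from the segment.

**Lemma 5.** *For every $n\ge1$ there are sequences $\Gamma_0,\dots,\Gamma_n$, each consisting of distinct sites, such that:*

1. *consecutive sites of $\Gamma_k$ are at distance $\ell$;*
2. *all neighbours of all sites of $\Gamma_{k+1}$ belong to $\Gamma_k$, and the first site of $\Gamma_{k+1}$ is a neighbour of the last site of $\Gamma_k$;*
3. *$|\Gamma_k|\le C_d(n-k+1)^d$, and every site has norm at most $Cn$ and first coordinate at least $4R$.*

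*Proof.* The bound on the first coordinate can be arranged by a final translation. For $d=1$, list $\Gamma_k=r\{k,k+2,\dots,2n-k\}$ in increasing and decreasing order alternately.

For $d\ge2$, the even sublattice of $\mathbb Z^d$ has the basis $\alpha_i=e_i-e_{i+1}$ for $i<d$ and $\alpha_d=e_{d-1}+e_d$. Starting from $z_0=0$, let
$$
\Gamma_k=\Big\{z_k+r\sum_im_i\alpha_i:\ -l_k<m_i\le l_k\Big\},\qquad l_k=C_1(n-k+1),
$$
where $C_1$ is a positive integer. A box with even sides has a Hamiltonian cycle, since it has a spanning rectangular grid with an even side. Order $\Gamma_k$ along such a cycle, beginning at $z_k$, and let $z_{k+1}$ be a neighbour of the last site.

Every neighbour of $z_{k+1}$ has the form $z_k+r\xi$, with $\xi$ even and $|\xi|<4$. Choose $C_1$ to bound the coordinates of all such $\xi$ in the basis $(\alpha_i)$. This gives the second property. $\square$

The concatenation of $\Gamma_0,\dots,\Gamma_n$ is the *itinerary*. A move to the next entry is a *step* if it stays within one $\Gamma_k$, and otherwise a *turn*. Every move has an admissible direction $\omega$, and for a step we have $\ell-R<a_\omega$.

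### 3.2. Towers and wells

Put $\nu=\frac14\min(\varepsilon,A-1)$ and $\theta=A^{\nu/20}$, and take $r$ and $\sigma$ from Lemma 4. For large $n$ put
$$
M_0=H=A^{n/10},\qquad \delta_k=\theta^kH^{-\nu}.
$$
For $k\ge1$ put $\kappa_k=\sigma M_{k-1}$, and define $L_k,u_k,M_k,\gamma_k$ from $\kappa_k$ by (3). Limits are now taken as $n\to\infty$, uniformly over the itinerary.

We have $\delta_k\le A^{-\nu n/20}\to0$. By (4), $\log M_k=A\log M_{k-1}+O(\log\log M_{k-1})$, whence
$$
\log M_k=(1+o(1))A^k\log H. \tag{9}
$$

**Definition 6.** A *tower* at an entry $z$ of $\Gamma_k$ is a measure supported in $\{|x-z|_\infty\le\delta_k\}$, with mass in $[M_k,M_k+M_k^{1-\varepsilon}]$. It is said to have *level* $k$.

Now let $z\in\Gamma_k$ with $k\ge1$. The occupation measure is *regular for $z$* if it is the sum of one tower at each earlier entry of the itinerary and a remainder. The mass of the remainder must be at most the number of those entries plus one.

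The polymer is *ready for $z$* at time $t$ if its occupation measure is regular for $z$, and there is a point $y$, determined by the past, with
$$
|X_t-y|\le\gamma_ku_k,\qquad |y-z|_\infty\le\delta_k-(J+1)u_k,\qquad |b_t(y)|\le\|f\|_\infty .
$$

**Lemma 7.** *Suppose that the occupation measure is regular for $z\in\Gamma_k$, and let $b$ be its force. Let $z^-$ be the preceding entry. For a turn let $I$ be the segment $[z^-,z]$, and for a step let $I$ be its final portion of length $\ell-R$.*

1. *On a neighbourhood of $I$ of fixed width,*
$$
b=M_{k-1}\big(F(\cdot-z)+o(1)\big)\quad\text{in }C^1,
$$
*provided that, for a step, the force of the level $k$ tower at $z^-$ is omitted.*
2. *There is a fixed $\rho_0\in(0,\ell-R)$ such that*
$$
(x-x')\cdot(b(x)-b(x'))\le-\tfrac12\kappa_k|x-x'|^2
$$
*on the ball of radius $\rho_0$ about $z$. In this ball $b$ has a unique zero $y$, and $|y-z|_\infty\le\delta_k-(J+1)u_k$ for large $n$.*

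*Proof.* Put $M_{-1}=1$. The remainder and the towers of level at most $k-2$ have total mass at most
$$
Cn^{d+1}M_{k-2}=o(H^{-\nu}M_{k-1}).
$$
By (G1) and (G2), the only towers of level $k-1$ acting near $I$ are those at the $2d$ neighbours of $z$. Their masses are $M_{k-1}(1+o(H^{-\nu}))$. By (G2), no tower of level $k$ acts near $I$ except the omitted one. Since $f$ and $Df$ are uniformly continuous, the first assertion follows.

No tower of level $k$ acts near $z$, because $\ell>R$. As $DF(0)=-\sigma\,\mathrm{Id}$, we obtain the stated inequality on a small fixed ball, and a unique zero $y=z+o(1)$ there.

Let $z+v+\xi_v$ be the barycentre of the level $k-1$ tower at $z+v$, so that $|\xi_v|_\infty\le\delta_{k-1}$. Taylor expansion of the equation $b(y)=0$ gives
$$
\sigma(y-z)=-\sum_vDf(v)\,\xi_v+o\big(|y-z|+\delta_{k-1}\big).
$$
By Lemma 4, $|y-z|_\infty\le\theta'\delta_{k-1}$ for a fixed $\theta'<\theta$. Finally $\delta_k=\theta\delta_{k-1}$ and $u_k\le H^{-1/3}=o(\delta_{k-1})$. $\square$

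Suppose that the polymer is ready for $z\in\Gamma_k$ at a stopping time $t$. By Lemma 7, $g=b_t(y+\cdot)$ satisfies (5) with $\kappa=\kappa_k$ and $\eta=o(1)$. Apply Lemma 3 to $X_{t+\cdot}-y$, with $\omega$ pointing from $z$ to the next entry $z^+$. With conditional probability at least $M_k^{-6\varepsilon}$, the polymer builds a tower at $z$ and finishes within $u_k$ of $y+Ju_k\omega$. We then say that it has *escaped* from $z$. At that moment its occupation measure is regular for $z^+$.

### 3.3. Passage from one well to the next

After an escape, the drift carries the polymer to the next well at bounded cost in probability.

**Lemma 8.** *The constant $J$ can be chosen so that the following holds for large $n$. Given an escape from $z$, with conditional probability at least $1/2$ the polymer becomes ready for $z^+$ within unit time, staying meanwhile within distance $R$ of $[z,z^+]$.*

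*Proof.* Let $z\in\Gamma_k$, and write $\kappa,u,M$ for $\kappa_k,u_k,M_k$. Restart the clock and the Brownian motion at the time of escape. During the next unit of time, new occupation measure adds at most $\|f\|_\infty$ to the force.

The first two phases below take time $O(1/\kappa)$. Since $\kappa u^2\to\infty$, we may assume that $|B|\le u$ throughout them, discarding an event of probability $o(1)$. The path $\widehat X=X-B$ is differentiable, and its velocity is the force at $\widehat X+B$. We shall choose a small constant $\epsilon_0$, and then choose $J$ large.

*Phase 1: leaving the new tower.* Put $\rho_1=R-\epsilon_0$ for a step and $\rho_1=\epsilon_0$ for a turn. Consider points
$$
x=y+\rho\omega',\qquad Ju/2\le\rho\le\rho_1,\qquad |\omega'|=1,\qquad |\omega'-\omega|\le\epsilon_0 .
$$
No other tower of level $k$ acts within distance $u$ of these points. For a step this follows from (G2), and for a turn from $\ell>R$.

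The force from the lower levels and the earlier remainder is $C\kappa$-Lipschitz, and is bounded by $\|f\|_\infty$ at $y$. Apart from mass at most one, the new tower has mass $M'\sim M$ within distance $u$ of $y$. Moreover $|Df(x')|\le C|x'|^{p-1}$ for all $x'$, and $\varphi(\rho)\ge c\rho^p$ on $(0,\rho_1]$. Since $\kappa\rho/(M\rho^p)=\psi(0)(u/\rho)^{p-1}$, the total force at any point within $u$ of $x$ is
$$
M'\varphi(\rho)\Big(\omega'+O\big((u/\rho)^{q-1}\big)\Big).
$$
The implied constant does not depend on $J$.

For large $J$, it follows that $\rho=|\widehat X-y|$ satisfies $\dot\rho\ge cM\rho^p$. The direction of $\widehat X-y$ changes by at most $C\rho^{-1}(u/\rho)^{q-1}$ per unit increase of $\rho$. Hence $\rho$ reaches $\rho_1$ in time $O(1/(Mu^{p-1}))=O(1/\kappa)$, while the direction stays within $CJ^{1-q}<\epsilon_0$ of $\omega$. At the end of this phase,
$$
|X-(z+\rho_1\omega)|\le CJ^{1-q}+o(1). \tag{10}
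$$

*Phase 2, for a turn.* By Lemma 7, the force near $[z,z^+]$ is $M(F(\cdot-z^+)+o(1))$. By Lemma 4, the flow $\dot x=F(x-z^+)$ carries $z+\epsilon_0\omega$ along the segment towards $z^+$. Take $J$ large. Then (10) and Gronwall's inequality bring $X$ within $\rho_0/10$ of $z^+$ in time $O(1/M)$.

*Phase 2, for a step.* Let $x(t)$ be the trajectory of the same flow from $z+R\omega$, stopped at distance $\rho_0/20$ from $z^+$. By Lemma 4 it follows the segment, and it stops in finite time.

By Lemma 7, the force in a thin tube about this trajectory is
$$
M_{k-1}\big(F(\cdot-z^+)+o(1)\big)+G,
$$
where $G$ is the force of the new tower. Choose the tube, independently of $\epsilon_0$, so that $\omega\cdot F(\cdot-z^+)\ge c$ and $\omega\cdot G\ge|G|/2$ within it. Inside the tube, $\omega\cdot(\widehat X-z)$ then increases at rate at least $|G|/2$.

For large $J$, (10) shows that $\widehat X$ starts this phase within $2\epsilon_0$ of $z+R\omega$. The force $G$ vanishes once $\omega\cdot(\widehat X-z)$ exceeds $R+o(1)$. Hence $\int|G(X_t)|\,\mathrm dt\le5\epsilon_0$ up to any exit from the tube. By Gronwall's inequality, $X$ follows $x(M_{k-1}t)$ to within $C\epsilon_0+o(1)$, with $C$ independent of $\epsilon_0$. For small $\epsilon_0$ it therefore stays in the tube, and comes within $\rho_0/10$ of $z^+$ in time $O(1/\kappa)$.

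*Phase 3: settling.* Let $z^+$ have level $j$, and let $y^+$ be the zero given by Lemma 7 at the time of escape. Stop when $|X-y^+|\le\gamma_ju_j$, or $|X-z^+|=\rho_0$, or the clock reaches $1$. Before then, the drift of $|X-y^+|^2$ is at most
$$
-\kappa_j\gamma_j^2u_j^2+C=-L_j+C .
$$
So this phase has mean duration $O(1/L_j)$, and $|X-y^+|^2$ is a supermartingale during it. The second alternative has probability at most $1/100+o(1)$, and the third has probability $o(1)$. Under the first, the polymer is ready for $z^+$. $\square$

### 3.4. The probability of a trap

Write $X^1$ for the first coordinate of $X$.

**Definition 9.** For a repulsive interaction $f$ of range $R$, the *trapping probability* is
$$
\varpi_f(T)=\mathbb P\big[-R<X^1_t<\log T\text{ for }t\in[0,1],\ \ R<X^1_t<\log T\text{ for }t\in[1,T]\big].
$$

**Theorem 10.** *If $f$ is flat then $\varpi_f(T)=T^{-o(1)}$ as $T\to\infty$.*

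*Proof.* We build the towers of level $0$ by brute force. Consider the piecewise linear path from the origin which visits the sites of $\Gamma_0$ in order. It takes unit time for each move and rests for time $H$ at each site. Require $X$ to stay within $\delta_0$ of this path.

The occupation measure is then regular for the first site of $\Gamma_1$, and Lemma 7 supplies a point $y$. For one more unit of time, require $X$ to stay within $\gamma_1u_1$ of the straight path from its current position to $y$. The polymer is then ready for that site.

The total duration is $T_0\le Cn^dH$, and both tubes have radius at least $H^{-1/2}$. The Brownian small-ball estimate and the Cameron–Martin formula give these requirements Wiener measure at least $\exp(-C(HT_0+n^2))$. The drift in (1) is bounded by $\|f\|_\infty T_0$ up to time $T_0$. So by (2) their probability for the polymer is at least
$$
\exp(-CT_0^3)=\exp(-o(A^n)).
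$$

Now apply Lemmas 3 and 8 alternately along the rest of the itinerary, ending with an escape from the last entry in any direction. By (9) and Lemma 5,
$$
\sum_{k=1}^n|\Gamma_k|\log M_k\le2C_d\sum_{k=1}^n(n-k+1)^dA^{k-n}\log M_n\le C_2\log M_n ,
$$
where $C_2$ depends only on $d$ and $p$. For large $n$, the whole construction therefore succeeds with probability at least
$$
e^{-o(A^n)}\prod_{k=1}^n\big(\tfrac12M_k^{-6\varepsilon}\big)^{|\Gamma_k|}\ge M_n^{-7C_2\varepsilon}.
$$
It lasts for time at least $M_n$. Throughout that time $-R<X^1\le Cn$, and $X^1>R$ from time $1$ onwards.

The final mass of the $n$th construction satisfies $\log M_n\sim\frac n{10}A^n\log A$. Given large $T$, take the least large $n$ for which $M_n\ge T$. Then $M_n\le T^{2A}$ and $Cn<\log T$. Hence $\varpi_f(T)\ge T^{-14AC_2\varepsilon}$, and $\varepsilon$ was arbitrary. $\square$

## 4. Application to the displacement of the polymer

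Theorem 10 concerns a polymer with no past. In order to use it repeatedly, we must show that the polymer often gets out of range of its past. The sign of the interaction provides this.

### 4.1. Fresh starts at record times

Put $\overline X_t=\sup_{s\le t}X^1_s$, and let $(\mathcal F_t)$ be the underlying filtration.

**Lemma 11.** *Let $f$ be repulsive of range $R$, with Lipschitz constant at most $K$, and let $T\ge3$. Let $\tau$ be a stopping time. Consider the event that $\tau<\infty$, that $X^1_\tau=\overline X_\tau$, and that the time spent in $\{x_1\ge\overline X_\tau-1\}$ before $\tau$ is at most $T$. On this event,*
$$
\mathbb E\big[\overline X_{\tau+T}-\overline X_\tau\mid\mathcal F_\tau\big]\le C(K,R)\,\frac{\log T}{\varpi_f(T)^2}.
$$

*Proof.* Put $h_i=2^i/T$, and let $I$ be least such that $h_I\ge2R+h_0$. Then $h_I\le4R+2$ and $I\le C\log T$.

An *attempt* begins at a record time of $X^1$, at level $m$ say. It consists of $I$ stages followed by a trial.

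* In stage $i$, for $0\le i<I$, the process $X^1-m+h_0$ must pass from $h_i$ to $2h_i$ within time $h_i$, without reaching $0$.
* In the trial, the increments of $X$ must realize the event of Definition 9.

The attempt fails as soon as a requirement is violated. The first attempt begins at $\tau$. After a failure, the next begins when the running maximum has risen by a further $h_0$. No attempt begins after time $\tau+T$, or after a success.

*The stages.* The first component of $f$ satisfies $f_1(x)\ge0$ for $x_1\ge0$, and $f_1(x)\ge-K|x_1|$ everywhere. During the stages $X^1\ge m-h_0$. The path before the attempt lies in $\{x_1\le m\}$, and has spent time at most $2T$ in $\{x_1\ge m-h_0\}$. So it contributes at least $-2K$ to the drift of $X^1$. The stages themselves last at most $h_I$. Thus during the stages the drift of $X^1$ is at least $-K_1$, for some $K_1=K_1(K,R)$.

Compare with Brownian motion of drift $-K_1$ started at $h_i$. It leaves $(0,2h_i)$ at the top with probability $1/(1+e^{2K_1h_i})$, and its mean exit time is at most $h_i^2$. Stage $i$ therefore succeeds with conditional probability at least $\max(c,\frac12-Ch_i)$. On multiplying these bounds, we see that once stage $i$ has begun, all remaining stages are completed with conditional probability at least $ch_i$.

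Condition on the past at the start of the attempt, and let $\pi$ be the probability that the trial is reached. By the last paragraph, stage $i$ is begun with probability at most $C\pi/h_i$. In particular $h_0\le C\pi$.

Failure in stage $i$ raises the running maximum by at most $2h_i$. An attempt which reaches the trial raises it by at most $h_I+\log T$. Including the further rise $h_0$, the mean advance due to the attempt is at most
$$
h_0+\sum_{i<I}2h_i\cdot\frac{C\pi}{h_i}+\pi(h_I+\log T)\le C\pi\log T. \tag{11}
$$

*The trial.* This starts at a record level which is at least $m+2R$. So long as its requirements hold, the path before the attempt is out of range. The path during the stages exerts a bounded force, and is out of range after the first unit of time. By (2), the attempt therefore succeeds with probability at least $c\pi\varpi_f(T)^2$.

Comparison with (11) shows that the mean advance of each attempt is at most $C\varpi_f(T)^{-2}\log T$ times its probability of success. At most one attempt succeeds. A successful trial lasts beyond $\tau+T$, so the sum of all the advances bounds $\overline X_{\tau+T}-\overline X_\tau$. Summing over attempts proves the lemma. $\square$

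### 4.2. Failure of the Tóth–Werner conjecture

**Theorem 12.** *Let $f$ be a flat interaction on $\mathbb R^d$, with $d\ge1$. For every $\varepsilon>0$,*
$$
t^{-\varepsilon}\sup_{s\le t}|X_s|\longrightarrow0
$$
*almost surely and in $L^1$. In particular, for $d=1$ the Tóth–Werner conjecture is false for every flat interaction, and the Durrett–Rogers conjecture is true for every flat interaction.*

*Proof.* Lemma 11 with $\tau=0$ and Theorem 10 give $\mathbb E[\overline X_T]\le T^{o(1)}$. The law of $X$ is invariant under orthogonal maps, so
$$
\mathbb E\Big[\sup_{s\le T}|X_s|\Big]\le2d\,\mathbb E[\overline X_T]\le T^{o(1)}.
$$
Almost sure convergence follows from Markov's inequality and the Borel–Cantelli lemma along $T=2^j$, since the supremum increases with $T$. $\square$

The form of the conjecture in [10] requires $f$ to be strictly positive on the whole positive half-line. This does not rescue it.

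**Corollary 13.** *There is an odd Schwartz function $f$ on $\mathbb R$, strictly positive on $(0,\infty)$, and a sequence $t_j\to\infty$, such that $t_j^{-\varepsilon}\sup_{s\le t_j}|X_s|\to0$ in probability for every $\varepsilon>0$. In particular $X_t/t^{2/3}$ has no non-degenerate limit in law.*

*Proof.* Let $f^{(1)}$ be the smooth example following Definition 1. Let $g_j$ be smooth and odd. Require its restriction to $[0,\infty)$ to be positive on $(1/2,j+1)$, zero elsewhere, and non-increasing near $j+1$. Put $f^{(j+1)}=f^{(j)}+a_jg_j$ with $a_j>0$. Each $f^{(j)}$ is flat, of range $j$.

Given $f^{(j)}$, use Theorem 12 to choose $t_j>t_{j-1}+1$ (with $t_0=0$) such that, for this interaction,
$$
\mathbb P\Big[\sup_{s\le t_j}|X_s|>t_j^{1/j}\Big]<1/j .
$$
Then choose $a_j$ so small that the first $j$ Schwartz seminorms of $a_jg_j$ are below $2^{-j}$. By (2), we may also require that the laws on $[0,t_j]$ for $f^{(j)}$ and $f^{(j+1)}$ differ by at most $2^{-j}$ in total variation.

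The limit $f$ is odd, Schwartz and positive on $(0,\infty)$. For it the displayed probability is at most $1/j+2^{1-j}$. $\square$

### 4.3. The Durrett–Rogers conjecture for generic interactions

Take $d=1$ and $K,R>0$. Let $\mathcal R$ be the set of all odd $K$-Lipschitz functions which vanish outside $[-R,R]$ and satisfy $xf(x)\ge0$. It is a compact metric space under the uniform norm.

**Theorem 14.** *There is a dense $G_\delta$ subset of $\mathcal R$ on which $X_t/t\to0$ almost surely, while $X_t/t^{2/3}$ has no non-degenerate limit in law.*

*Proof.* Flat interactions are dense in $\mathcal R$. Indeed, replace the profile $\varphi$ by $(1-a)(\varphi-a)_+$ for small $a>0$, mollify, and add a small positive multiple of $\rho^3(R-\rho)_+^2$.

By (2), $f\mapsto\varpi_f(T)$ is continuous for each $T$. Theorem 10 therefore shows that
$$
\mathcal G=\bigcap_{j\ge3}\ \bigcup_{T\ge j}\{f\in\mathcal R:\varpi_f(T)>T^{-1/j}\}
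$$
is a dense $G_\delta$. Let $f\in\mathcal G$. Lemma 11 gives $\mathbb E[\sup_{s\le T}|X_s|]\le T^{o(1)}$ along a sequence $T\to\infty$. This excludes a non-degenerate limit for $X_t/t^{2/3}$.

For the speed, choose $T$ arbitrarily large such that the bound in Lemma 11 is at most $\sqrt T/2$. Let $\tau_j$ be the hitting time of $j\sqrt T$, and suppose that it is finite, with $j\ge1$. There are two cases.

* If more than time $T$ has been spent in $[j\sqrt T-1,j\sqrt T]$ before $\tau_j$, then $\tau_j-\tau_{j-1}>T$.
* Otherwise Lemma 11 and Markov's inequality give $\mathbb P[\tau_{j+1}-\tau_j>T\mid\mathcal F_{\tau_j}]\ge1/2$.

Consequently $\mathbb P[\tau_{2j+2}-\tau_{2j}>T\mid\mathcal F_{\tau_{2j}}]\ge1/2$ whenever $\tau_{2j}<\infty$. The strong law for bounded martingale differences yields $\liminf_j\tau_{2j}/j\ge T/2$ almost surely. Hence $\limsup_tX_t/t\le4/\sqrt T$. Let $T\to\infty$, and apply the same argument to $-X$. $\square$

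## 5. Conclusion

Symmetry, repulsion and short range do not determine the scaling of a Brownian polymer. If the repulsion vanishes to order greater than one at the origin, as in Definition 1, then the polymer moves more slowly than any power of time, in every dimension. The Tóth–Werner conjecture therefore needs a further hypothesis, and positive definiteness of the potential is the natural candidate.

Three questions are left open.

1. What happens if $f'(0)>0$ but the potential is not positive definite? The lattice heuristics of [4] suggest that slow behaviour can persist. Our proof does not apply, since the masses of successive generations would then grow only geometrically.
2. How fast does the polymer actually spread for a flat interaction? We have proved an upper bound only.
3. Does the Durrett–Rogers conjecture hold for every $f\in\mathcal R$? Our arguments obtain zero speed from trapping, so positive definite potentials with empty initial profile will need a different method.
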